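\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bw}{\bigwedge}
\newcommand{\oo}{\otimes}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\dd}{\underline{d}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Pc}{\check{\mathbb{P}}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The Ottaviani--Paoletti conjecture]{On the vanishing of syzygies of Veronese embeddings:\\ the Ottaviani--Paoletti conjecture}
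\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Ottaviani and Paoletti: in characteristic zero, the degree $d$ Veronese embedding of $\bb{P}^n$ has the Green--Lazarsfeld property $N_{3d-3}$ for all $n$ and all $d$. This is optimal for $n\geq 2$ and $d\geq 3$. We deduce it from a vanishing theorem for tensor powers of the kernel bundle, which also determines the range of $N_p$ for many Segre--Veronese embeddings. The proof combines an induction on the degree, carried out over the family of all hyperplanes, with an operation that removes a column from the partitions occurring in Koszul homology.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix positive integers $n$ and $d$, and let $X\subset\bb{P}^A$, with $A=\binom{n+d}{d}-1$, be the $d$-th Veronese embedding of complex projective $n$-space. Write $S$ and $R$ for the homogeneous coordinate rings of $\bb{P}^A$ and $X$, and set
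\[K_{p,q}(n,d)=\Tor_p^S(R,\bb{C})_{p+q}.\]
One says that $X$ has property $N_p$ if $K_{i,q}(n,d)=0$ whenever $i\leq p$ and $q\geq 2$, so that the resolution of the ideal of $X$ is linear for $p$ steps. These groups are computed by the kernel bundle
\[M_d=\ker\left(H^0(\bb{P}^n,\mc{O}(d))\oo\mc{O}\lra\mc{O}(d)\right).\]

\begin{main*}
For all $n,d\geq 1$ and $b,k\geq 0$ we have
\begin{equation}\label{eq:main}
H^q\left(\bb{P}^n,M_d^{\oo k}(b)\right)=0\quad\text{if }q\geq 2\text{ and }k-q\leq 3d-3+2b.
\end{equation}
In particular
\begin{equation}\label{eq:OP}
K_{p,q}(n,d)=0\quad\text{for }q\geq 2\text{ and }p\leq 3d-3.
\end{equation}
If $n\geq 2$ and $d\geq 3$, then $X$ has property $N_p$ if and only if $p\leq 3d-3$.
\end{main*}

The smallest case covered by the last assertion is the cubic Veronese surface. Its Betti table, with $\dim K_{p,q}(2,3)$ in column $p$ and row $q$, is
\[
\begin{array}{c|cccccccc}
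 &0&1&2&3&4&5&6&7\\ \hline
0&1&.&.&.&.&.&.&.\\
1&.&27&105&189&189&105&27&.\\
2&.&.&.&.&.&.&.&1
\end{array}
\]
and row $2$ begins in column $3d-2=7$. The theorem says that row $2$ begins in column $3d-2$ for every $d\geq 3$, however large the dimension $n\geq 2$ is.

The ``only if'' part is due to Ottaviani and Paoletti \cite[Theorem~2.1]{OP}, who conjectured the converse. Their conjecture was known for $n=2$ by work of Green and Birkenhake \cite{G1,Bir}, and for $d=3$ by a computer-assisted argument of Vu \cite{Vu}. The case $d=2$ follows from the resolution of J\'ozefiak, Pragacz and Weyman \cite{JPW}. For $n\geq 3$ and $d\geq 4$, the best published bound that we know of is property $N_{d+1}$. It was proved by Bruns, Conca and R\"omer \cite{BCR1}, and improves Green's $N_d$ \cite{G2}. Our proof uses none of these special cases.

The conjecture is also part of the prediction of Ein and Lazarsfeld \cite{EL} for the two ends of every row of the Betti table. Park \cite{Park} established the predicted order of growth of the row beginnings, and Kemeny \cite{Kem} studied the end of row $1$. We do not settle the other cases of that prediction.

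For Segre embeddings, property $N_p$ was determined by Rubei \cite{Rub}. Oeding, Raicu and Sam \cite{ORS} extended her results by splitting off one factor at a time. Since \eqref{eq:main} applies to full tensor powers, it can be fed into their method. We show in Section~\ref{sec:segre} that the embedding of a product of $m\geq 2$ projective spaces by $\mc{O}(d_1,\cdots,d_m)$, with $d_1\leq\cdots\leq d_m$, has property $N_p$ for
\[p\leq\min(3d_1-3,\,2d_2+1).\]
This is often sharp, and it improves the bound $d_1+1$ of \cite{BCR2} as soon as $d_1\geq 3$.

We prove the Main Theorem by induction on $d$. The forms vanishing on a hyperplane give a copy of $M_{d-1}$ inside $M_d$, and we compare $M_d^{\oo k}$ with $M_{d-1}^{\oo(k-3)}$. The obstructions to this comparison are cohomology groups on the hyperplane, and they do not vanish. However, when the hyperplane varies, the Borel--Weil theorem shows that only Schur functors with a short first row can contribute. We rule these out by repeatedly removing a column.

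The hyperplane induction is in the spirit of Hirschowitz's m\'ethode d'Horace \cite{Hir}, and a family of hyperplanes also appears in \cite{Park}. The use of Bott's theorem to turn shapes of partitions into vanishing follows \cite{ORS}. Column removal is a variant of the long exact sequence of Raicu \cite{Rai} used in \cite{Vu}, which removes a single box.

Section~\ref{sec:prelim} sets up notation. Section~\ref{sec:columns} introduces column removal and proves the estimates on partitions. The Main Theorem is proved in Section~\ref{sec:vanishing}. Section~\ref{sec:segre} treats Segre--Veronese embeddings, and Section~\ref{sec:examples} contains examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Syzygies}

Let $Y$ be a product of projective spaces and $L$ a very ample line bundle on it. Put $V=H^0(Y,L)$ and $M_L=\ker(V\oo\mc{O}_Y\to L)$. There is an exact sequence
\[0\lra\bw^kM_L\lra\bw^kV\oo\mc{O}_Y\lra\bw^{k-1}V\oo L\lra\cdots\lra L^k\lra 0.\]
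The bundles $L^t$ with $t\geq 0$ have no higher cohomology, and taking sections gives a strand of the Koszul complex of the coordinate ring. Hence the syzygy groups of $(Y,L)$ satisfy
\begin{equation}\label{eq:Kpq}
K_{p,q}(Y,L)\cong H^q\Big(Y,\bw^{p+q}M_L\Big)\cong H^2\Big(Y,\bw^{p+2}M_L\oo L^{q-2}\Big)\quad\text{for }q\geq 2.
\end{equation}
In characteristic zero an exterior power is a direct summand of the tensor power. So \eqref{eq:main} implies \eqref{eq:OP}.

\subsection{Representation theory}

For a partition $\kappa$ we write $S_\kappa$ for the Schur functor, $|\kappa|$ for the size and $\ell(\kappa)$ for the number of rows. Thus $S_{(t)}=\Sym^t$, and $S_\kappa U\neq 0$ exactly when $\dim U\geq\ell(\kappa)$. We use three consequences of the Littlewood--Richardson rule \cite[Chapter~2]{Wey}.
\begin{itemize}
\item If $r=\ell(\kappa)=\dim F$ and $\bar\kappa=(\kappa_1-1,\cdots,\kappa_r-1)$, then $S_\kappa(U\oplus F)$ contains $S_{\bar\kappa}U\oo\bw^rF$.
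\item If $S_\lambda$ occurs in $S_\mu\oo S_\nu$, then $\mu\subseteq\lambda$.
\item If $\bw^r$ occurs in $\Sym^{a_1}\oo\cdots\oo\Sym^{a_s}$, then all $a_i\leq 1$ and $\sum a_i=r$.
\end{itemize}

Let $U$ be a vector space of dimension $n+1$. We write $\bb{P}U$ for its space of rank one quotients and $\Pc$ for its space of lines. On $\Pc$ we have the tautological sequence
\[0\lra\mc{L}\lra U\oo\mc{O}_{\Pc}\lra\mc{Q}\lra 0.\]
The Borel--Weil theorem \cite[Corollary~4.1.9]{Wey} gives $H^0(\Pc,S_\kappa\mc{Q}^*\oo\mc{L}^{-w})=0$ for $\kappa_1>w$. By Serre duality,
\begin{equation}\label{eq:BW}
H^n\left(\Pc,S_\kappa\mc{Q}\oo\mc{L}^{w}\oo\omega_{\Pc}\right)=0\quad\text{if }\kappa_1>w.
\end{equation}

\subsection{Tensor products of kernel bundles}

Let $\dd=(d_1,\cdots,d_P)$ be a sequence of positive integers and let $b\in\bb{Z}$. Put $d_J=\sum_{i\in J}d_i$, and let $\Sym^t=0$ for $t<0$. Consider the complex with terms
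\[C^q(\dd;b)(U)=\bigoplus_{J\subseteq\{1,\cdots,P\},\ |J|=q}\Sym^{b+d_J}U\oo\bigotimes_{i\notin J}\Sym^{d_i}U.\]
Its differential multiplies one of the factors $\Sym^{d_i}U$ into the first factor, with the Koszul signs. We denote its $q$-th cohomology by $T^q(\dd;b)(U)$. This is a polynomial functor of $U$, homogeneous of degree $b+\sum d_i$, and it vanishes if $q>P$. We call $b$ the \emph{twist}, and write $d^k$ for the constant sequence of length $k$.

The tensor product of the complexes $\Sym^{d_i}U\oo\mc{O}\to\mc{O}(d_i)$ on $\bb{P}U$ is a right resolution of $\bigotimes M_{d_i}$. Therefore
\begin{equation}\label{eq:T}
T^q(\dd;b)(U)=H^q\left(\bb{P}U,M_{d_1}\oo\cdots\oo M_{d_P}(b)\right)\quad\text{for }b\geq 0.
\end{equation}
The same formula computes higher direct images on a projective bundle. Taking $\dim U=\ell(\kappa)$ in \eqref{eq:T}, we see that
\begin{equation}\label{eq:rows}
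\text{if }q\geq 1,\ b\geq 0\text{ and }S_\kappa\text{ occurs in }T^q(\dd;b),\text{ then }\ell(\kappa)\geq q+1.
\end{equation}

\section{Shapes of syzygies via column removal}\label{sec:columns}

In this section $P$ always denotes the length of $\dd$. The goal is the following result, which concerns the groups that will arise as obstructions in Section~\ref{sec:vanishing}.

\begin{theorem}\label{thm:shape}
Let $d\geq 2$, and let $\dd$ have $P\leq 3d-2$ entries, each equal to $d-1$ or $d$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $b=d$, and at least three entries of $\dd$ are equal to $d$;
\item[(b)] $b\geq 2d-1$.
\end{itemize}
Then $T^q(\dd;b)=0$ for $q\geq 2$, and every $S_\kappa$ occurring in $T^1(\dd;b)$ satisfies
\[\kappa_1+P\geq 6d-6.\]
\end{theorem}

\subsection{Removing a column}

\begin{lemma}\label{lem:column}
Suppose that $S_\kappa$ occurs in $T^q(\dd;b)$, and let $r=\ell(\kappa)\geq 1$. Then there exist $\epsilon\in\{0,1\}$, a sequence $\dd'$ obtained from $\dd$ by deleting exactly $r-\epsilon$ entries, and a partition $\kappa'\subseteq(\kappa_1-1,\cdots,\kappa_r-1)$, such that $S_{\kappa'}$ occurs in $T^q(\dd';b-\epsilon)$.
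\end{lemma}

\begin{proof}
Take $\dim U\geq|\kappa|$ and $\dim F=r$. Write
\[\Sym^t(U\oplus F)=\Sym^tU\oplus I_t,\qquad I_t=\bigoplus_{a\geq 1}\Sym^aF\oo\Sym^{t-a}U.\]
Filter the complex $C(\dd;b)(U\oplus F)$ by the degree in $F$ of the first tensor factor. This filtration is finite and $\GL(U)\times\GL(F)$-equivariant. Multiplication by $I_{d_i}$ raises the filtration degree, so the associated graded complex is
\[\bigoplus_{\epsilon\geq 0}\ \bigoplus_{D\subseteq\{1,\cdots,P\}}\Sym^\epsilon F\oo\bigotimes_{i\in D}I_{d_i}\oo C\big((d_i)_{i\notin D};\,b-\epsilon\big)(U).\]

The representation $T^q(\dd;b)(U\oplus F)$ contains $S_{\bar\kappa}U\oo\bw^rF$. By semisimplicity, so does
\[\Sym^\epsilon F\oo\bigotimes_{i\in D}I_{d_i}\oo T^q\big((d_i)_{i\notin D};\,b-\epsilon\big)(U)\]
for some $\epsilon$ and $D$. The presence of $\bw^rF$ forces $\epsilon\leq 1$, and forces each factor $I_{d_i}$ to contribute degree exactly one in $F$. Hence $|D|=r-\epsilon$. The presence of $S_{\bar\kappa}U$ forces the last factor to contain some $S_{\kappa'}U$ with $\kappa'\subseteq\bar\kappa$.
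\end{proof}

Suppose that $q\geq 1$ and $b\geq 0$, and apply Lemma~\ref{lem:column} repeatedly for as long as the twist is non-negative. By \eqref{eq:rows}, each step deletes at least $q$ entries. The process therefore stops, and it does so at twist $-1$, after at least $b+1$ steps. At least $q$ entries remain at the end. This proves:

\begin{corollary}\label{cor:green}
If $q\geq 1$, $b\geq 0$ and $T^q(\dd;b)\neq 0$, then $P\geq q(b+2)$.
\end{corollary}

For $q=1$ this is the tensor form of Green's vanishing theorem \cite{G2}. For $q\geq 2$ we need a better slope.

\begin{lemma}\label{lem:slope}
If $q\geq 2$, $b\geq 0$, all $d_i\geq 3$ and $T^q(\dd;b)\neq 0$, then $P\geq 3b$.
\end{lemma}

\begin{proof}
We use induction on $P$, and may assume $b\geq 1$. Let $S_\kappa$ occur in $T^q(\dd;b)$, and put $r=\ell(\kappa)\geq 3$. If $r\geq 4$, then Lemma~\ref{lem:column} and the induction hypothesis give
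\[P\geq 3(b-\epsilon)+4-\epsilon\geq 3b.\]

If $r=3$, then $q=2$ and $H^2(\bb{P}^2,\bigotimes M_{d_i}(b))\neq 0$. By Serre duality there is a non-zero map $\bigotimes M_{d_i}\to\mc{O}(-b-3)$. On $\bb{P}^2$ the bundle $M_{d_i}$ has slope $-2/(d_i+3)\geq-1/3$, and it is slope semistable \cite{Fle,Pao}. In characteristic zero a tensor product of semistable bundles is semistable \cite[Theorem~3.1.4]{HL}. Comparing slopes gives $-P/3\leq-b-3$.
\end{proof}

\subsection{Bounding the first row}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
In both cases $b\geq d$. Suppose that $T^q(\dd;b)\neq 0$ for some $q\geq 2$. If $d\leq 5$, Corollary~\ref{cor:green} gives $P\geq 2d+4>3d-2$. If $d\geq 6$, Lemma~\ref{lem:slope} gives $P\geq 3d$. Both contradict the hypothesis.

Now let $S_\kappa$ occur in $T^1(\dd;b)$, and apply Lemma~\ref{lem:column} repeatedly until the twist is $-1$. For $-1\leq s\leq b$, consider the first stage at which the twist equals $s$. Let $\kappa^s$ be the partition at that stage, and put $r_s=\ell(\kappa^s)$. Let $P_s$ be the length of the sequence at that stage, and $i_s$ the number of its entries that are equal to $d$. Then $P_b=P$ and $P_{-1}\geq 1$, and for $0\leq s\leq b$ we have
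\begin{equation}\label{eq:chain}
r_s\geq 2,\qquad P_s\geq P_{s-1}+r_s-1.
\end{equation}
Each step shortens the first row, so $\kappa_1^s\leq\kappa_1-(b-s)$. Since $|\kappa^s|\leq r_s\kappa_1^s$, we get
\begin{equation}\label{eq:area}
r_s\cdot(\kappa_1-b+s)\geq(d-1)P_s+i_s+s\qquad(0\leq s\leq b).
\end{equation}
Let $u$ be the largest $s\geq 0$ with $r_s=2$, and let $v$ be the largest $s\geq 0$ with $r_s\leq 3$. In each case take the value $-1$ if there is no such $s$. Then $-1\leq u\leq v\leq b$, and \eqref{eq:chain} gives
\begin{equation}\label{eq:count}
P_u\geq u+2,\qquad P_v\geq 2v+2-u,\qquad P\geq 3b+2-u-v.
\end{equation}

\underline{Case (b)}. From \eqref{eq:count} we get $P\geq b+2\geq 2d+1$, and also $u\geq 2b+2-P\geq d+2$. Taking $s=u$ in \eqref{eq:area},
\[2\kappa_1\geq(d-1)(u+2)+u\geq d^2+4d-2.\]
Therefore $2(\kappa_1+P)\geq d^2+8d\geq 12d-12$, as required.

\underline{Case (a)}. Write $P=3d+2-u-v+y$, where $y\geq 0$ by \eqref{eq:count}. Since $P\leq 3d-2$ we have
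\[u+v\geq 4,\]
and in particular $v\geq 2$. Suppose that the conclusion fails, so that
\[\kappa_1\leq 6d-7-P=3d-9+u+v-y.\]
Substituting this and \eqref{eq:count} in \eqref{eq:area}, first for $s=v$ and then for $s=u$, gives
\begin{align*}
3(2d-9+u+2v)&\geq(d-1)(2v+2-u)+i_v+v,\\
2(2d-9+2u+v-y)&\geq(d-1)(u+2)+i_u+u\qquad(\text{if }u\geq 0).
\end{align*}
These rearrange to
\begin{align}
(2d-7)(v-3)+i_v&\leq(d+2)(u-2),\label{eq:three}\\
(d-4)(u-2)+i_u+2y&\leq 2(v-4)\qquad(\text{if }u\geq 0).\label{eq:two}
\end{align}

If $d=2$ then $u=v=2$, and if $d=3$ then $1\leq u\leq v\leq 3$. In both cases the left side of \eqref{eq:two} is at least $-1$ and the right side is at most $-2$. So we may assume $d\geq 4$.

If $u\leq 1$ then $v\geq 3$, which contradicts \eqref{eq:three}. Hence $u\geq 2$. Now \eqref{eq:two} gives $v\geq 4$, and then \eqref{eq:three} gives $u\geq 3$. Combining the two inequalities,
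\[(2d-7)\left(1+\tfrac12(d-4)(u-2)\right)\leq(d+2)(u-2).\]
This is impossible for $d\geq 7$, because then $(2d-7)(d-4)\geq 2(d+2)$.

For $4\leq d\leq 6$, the triples $(d,u,v)$ with $3\leq u\leq v\leq d$ that are allowed by \eqref{eq:two} are
\[(5,3,5),\ (6,3,5),\ (6,3,6),\ (6,4,6)\qquad\text{and}\qquad(4,3,4),\ (4,4,4),\ (5,4,5).\]
The first four violate \eqref{eq:three}, since $i_v\geq 3$ when $v=d$. For the last three, \eqref{eq:two} forces $i_u=y=0$. But these have $v=d$ and $u\geq d-1$, so
\[P-P_u\leq(2d+2-u)-(u+2)\leq 2.\]
At most two entries have been deleted by the time the twist is $u$. Hence $i_u\geq 1$, a contradiction.
\end{proof}

\section{Vanishing of syzygies of Veronese embeddings}\label{sec:vanishing}

The essential case of the Main Theorem is the following.

\begin{theorem}\label{thm:untwisted}
For every $d\geq 1$ we have $T^q(d^k;0)=0$ if $q\geq 2$ and $k\leq 3d-1$.
\end{theorem}

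We first explain how to pass to positive twists, since the induction needs them.

\begin{lemma}\label{lem:twist}
If Theorem~\ref{thm:untwisted} holds for a given $d$, then $T^q(d^k;b)=0$ for $q\geq 2$, $b\geq 0$ and $k\leq 3d-1+2b$.
\end{lemma}

\begin{proof}
We show by induction on $k$ that $T^q(d^k;b)\neq 0$ implies $k\geq 3d+2b$. For $b=0$ this is the hypothesis. For $b\geq 1$ apply Lemma~\ref{lem:column}, in which $r\geq 3$ by \eqref{eq:rows}. Induction gives $k-r+\epsilon\geq 3d+2(b-\epsilon)$, and so $k\geq 3d+2b$.
\end{proof}

\subsection{The universal hyperplane}

Let $\dim U=n+1\geq 3$ and $Z=\bb{P}U\times\Pc$, with projection $\pi\colon Z\to\Pc$. We omit pullbacks from the notation, and $(b)$ always denotes the twist by $\mc{O}_{\bb{P}U}(b)$. The map $\mc{L}\to U\oo\mc{O}_Z\to\mc{O}(1)$ vanishes along the smooth divisor $\mc{H}=\bb{P}(\mc{Q})$, and
\[\mc{O}_Z(\mc{H})=\mc{L}^{-1}(1).\]
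On $\mc{H}$ we have the relative kernel bundles $\Mb_d=\ker(\Sym^d\mc{Q}\to\mc{O}_{\mc{H}}(d))$, with exact sequences
\begin{equation}\label{eq:restrict}
0\lra\Sym^{d-1}U\oo\mc{L}|_{\mc{H}}\lra M_d|_{\mc{H}}\lra\Mb_d\lra 0.
\end{equation}
For a coherent sheaf $\mc{F}$ on $Z$ we define
\[\bb{T}^q(\mc{F})=H^{n+q}(Z,\mc{F}\oo\omega_{\Pc}).\]
Short exact sequences of sheaves give long exact sequences of these groups.

\begin{lemma}\label{lem:TT}
Let $\mc{E}$ be a vector bundle on $\bb{P}U$, and let $\mc{G}$ be a vector bundle on $\Pc$.
\begin{enumerate}
\item We have $\bb{T}^q(\mc{E})=H^q(\bb{P}U,\mc{E})$. If these groups vanish for all $q\geq 2$, then $\bb{T}^q(\mc{E}\oo\mc{G})=0$ for all $q\geq 2$.
\item Let $\mc{F}=\Mb_{d_1}\oo\cdots\oo\Mb_{d_P}(b)\oo\mc{L}^w$, a sheaf on $\mc{H}$, where $b\geq 0$. Assume that $T^q(\dd;b)=0$ for $q\geq 2$, and that every $S_\kappa$ occurring in $T^1(\dd;b)$ has $\kappa_1>w$. Then $\bb{T}^q(\mc{F})=0$ for all $q\geq 1$.
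\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the K\"unneth formula, since $\dim\Pc=n$. In part (2) we have $R^t\pi_*\mc{F}=T^t(\dd;b)(\mc{Q})\oo\mc{L}^w$. In the Leray spectral sequence, the terms contributing to $\bb{T}^q(\mc{F})$ are
\[H^{n+q-t}\left(\Pc,\,T^t(\dd;b)(\mc{Q})\oo\mc{L}^w\oo\omega_{\Pc}\right)\quad\text{with }t\geq q.\]
For $q\geq 1$, the only one that could be non-zero has $t=q=1$. It vanishes by \eqref{eq:BW}.
\end{proof}

\subsection{The induction on the degree}

\begin{proof}[Proof of Theorem~\ref{thm:untwisted}]
The case $d=1$ follows from Corollary~\ref{cor:green}. Let $d\geq 2$ and $k\leq 3d-1$. By induction and Lemma~\ref{lem:twist},
\begin{equation}\label{eq:induction}
H^q\left(\bb{P}U,M_{d-1}^{\oo j}(s)\right)=0\quad\text{for }q\geq 2,\ s\geq 0\text{ and }j\leq 3d-4+s.
\end{equation}
We may assume $n\geq 2$. Put $E=M_d^{\oo k}$, regarded as a bundle on $Z$. By Lemma~\ref{lem:TT}(1), we must show that $\bb{T}^q(E)=0$ for $q\geq 2$.

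\smallskip
\emph{Step 1: local bases.} Let $\mc{V}=\Sym^d\mc{Q}$, regarded as a bundle on $Z$. The exact sequence
\[0\lra\Sym^{d-1}U\oo\mc{L}\lra\Sym^dU\oo\mc{O}_Z\lra\mc{V}\lra 0\]
surjects term by term onto $0\to\mc{L}(d-1)\to\mc{O}(d)\to\mc{O}_{\mc{H}}(d)\to 0$. The kernels form an exact sequence of vector bundles
\begin{equation}\label{eq:MN}
0\lra M_{d-1}\oo\mc{L}\lra M_d\lra N\lra 0,\qquad N=\ker\big(\mc{V}\to\mc{O}_{\mc{H}}(d)\big).
\end{equation}

Near a point of $\mc{H}$, let $h$ be an equation for $\mc{H}$. Choose a basis $\{a_\alpha\}\cup\{f\}$ of $\mc{V}$ in which the $a_\alpha$ restrict to a basis of $\Mb_d$. Then the $a_\alpha$ together with $e=hf$ form a basis of $N$. Lift these elements to $M_d$, keeping their names, and adjoin a basis $\{c_\beta\}$ of $M_{d-1}\oo\mc{L}$. We obtain a basis of $M_d$ with elements of three types: $a$, $e$ and $c$. On $\mc{H}$, the elements of types $e$ and $c$ span the subbundle in \eqref{eq:restrict}.

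The tensor monomials $\mu$ in these elements form a basis of $E$. We write $\alpha(\mu)$ for the number of factors of type $a$ in $\mu$. These bases serve only to identify sheaves that are globally defined.

\smallskip
\emph{Step 2: enlarging $E$.} Let $\widetilde M$ be the kernel of the surjection $M_d\to\Mb_d$. It has the local basis $ha_\alpha,e,c_\beta$. Define
\[E'=E+\widetilde M^{\oo k}(3\mc{H})\ \subseteq\ E(3\mc{H}).\]
This sheaf has the local basis $h^{\min(0,\,\alpha(\mu)-3)}\mu$.

Filter $E'/E$ by the order $s\in\{1,2,3\}$ of the pole along $\mc{H}$. The $s$-th quotient is the subbundle of $E(s\mc{H})|_{\mc{H}}$ spanned by the $h^{-s}\mu$ with $\alpha(\mu)\leq 3-s$. By \eqref{eq:restrict}, it has a filtration whose quotients are direct sums of copies of
\[\Mb_d^{\oo i}(s)\oo\mc{L}^{k-i-s},\qquad 0\leq i\leq 3-s.\]
Here $i<s+2$, so Corollary~\ref{cor:green} gives $T^q(d^i;s)=0$ for all $q\geq 1$. By Lemma~\ref{lem:TT}(2) we have $\bb{T}^q(E'/E)=0$ for $q\geq 1$. It therefore suffices to prove that $\bb{T}^q(E')=0$ for $q\geq 2$.

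\smallskip
\emph{Step 3: filtering $E'$.} The sequence \eqref{eq:MN} induces a filtration of $E$ by subbundles $F_i$, where $F_i$ is spanned by the monomials with at most $i$ factors of type $a$ or $e$. The quotient $F_i/F_{i-1}$ is a direct sum of copies of $N^{\oo i}\oo\mc{M}_i$, where
\[\mc{M}_i=(M_{d-1}\oo\mc{L})^{\oo(k-i)}.\]
We filter $E'$ by the subsheaves $E'\cap F_i(3\mc{H})$.

Consider a monomial $\nu$ of length $i$ in the elements $a_\alpha$ and $f$, with $t$ factors equal to $f$. The corresponding basis element of $N^{\oo i}$ is $h^t\nu$. In $E'$ it is further multiplied by $h^{\min(0,\,i-t-3)}$, which gives $h^{\min(t,\,i-3)}\nu$. These elements form a basis of
\[\Lambda_i=N^{\oo i}+\mc{V}^{\oo i}\big((3-i)\mc{H}\big).\]
So the $i$-th quotient of our filtration of $E'$ is a direct sum of copies of $\Lambda_i\oo\mc{M}_i$. It remains to prove that
\begin{equation}\label{eq:goal}
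\bb{T}^q(\Lambda_i\oo\mc{M}_i)=0\quad\text{for }q\geq 2\text{ and }0\leq i\leq k.
\end{equation}

\smallskip
\emph{Step 4: the case $i\leq 3$.} Here $\Lambda_i=\mc{V}^{\oo i}((3-i)\mc{H})$. Thus $\Lambda_i\oo\mc{M}_i$ is the tensor product of $M_{d-1}^{\oo(k-i)}(3-i)$ with a bundle pulled back from $\Pc$. Since $k-i\leq 3d-4+(3-i)$, the vanishing \eqref{eq:goal} follows from \eqref{eq:induction} and Lemma~\ref{lem:TT}(1).

\smallskip
\emph{Step 5: the case $i\geq 4$.} Now $\Lambda_i\subseteq\mc{V}^{\oo i}$. As $k-i\leq 3d-4$, the argument of Step 4 gives $\bb{T}^q(\mc{V}^{\oo i}\oo\mc{M}_i)=0$ for $q\geq 2$. So \eqref{eq:goal} will follow once we show that
\begin{equation}\label{eq:obstruction}
\bb{T}^q\big((\mc{V}^{\oo i}/\Lambda_i)\oo\mc{M}_i\big)=0\quad\text{for }q\geq 1.
\end{equation}

Filter $\mc{V}^{\oo i}/\Lambda_i$ by powers of $h$. The $l$-th quotient is zero unless $0\leq l\leq i-4$. In that range it is the quotient of $\mc{V}^{\oo i}(-l\mc{H})|_{\mc{H}}$ by the span of the monomials with at most $l$ factors equal to $f$. Using the sequence $0\to\Mb_d\to\mc{V}|_{\mc{H}}\to\mc{O}_{\mc{H}}(d)\to 0$, it has a filtration whose quotients are direct sums of copies of
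\[\Mb_d^{\oo(i-t)}(td-l)\oo\mc{L}^l,\qquad l+1\leq t\leq i.\]
We tensor with $\mc{M}_i$ and filter further, using \eqref{eq:restrict} for $M_{d-1}$. The sheaf in \eqref{eq:obstruction} then has a filtration whose quotients are direct sums of copies of
\begin{equation}\label{eq:pieces}
\Mb_d^{\oo(i-t)}\oo\Mb_{d-1}^{\oo j}(b)\oo\mc{L}^w,\qquad b=td-l,\quad w=l+2(k-i)-j,
\end{equation}
where $0\leq j\leq k-i$.

The number of kernel bundles in \eqref{eq:pieces} is $P=i-t+j\leq k-1\leq 3d-2$. If $t=1$, then $l=0$ and $b=d$, and $i-t\geq 3$ of the kernel bundles have degree $d$. If $t\geq 2$, then $b\geq t(d-1)+1\geq 2d-1$. So Theorem~\ref{thm:shape} applies in both cases. Moreover $i-l\geq 4$ and $t\geq 1$, which gives
\[w+P=2k-(i-l)-t\leq 2(3d-1)-5=6d-7.\]
By Theorem~\ref{thm:shape}, the corresponding functors $T^q$ vanish for $q\geq 2$, and every $S_\kappa$ in $T^1$ has $\kappa_1\geq 6d-6-P>w$. Lemma~\ref{lem:TT}(2) now shows that $\bb{T}^q$ vanishes on \eqref{eq:pieces} for all $q\geq 1$. This proves \eqref{eq:obstruction}, and with it the theorem.
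\end{proof}

\begin{proof}[Proof of the Main Theorem]
For $q=2$, the vanishing \eqref{eq:main} follows from Theorem~\ref{thm:untwisted}, Lemma~\ref{lem:twist} and \eqref{eq:T}. For $q\geq 3$ we use induction on $k$, the case $k=0$ being clear. In the exact sequence
\[H^{q-1}\big(M_d^{\oo(k-1)}(b+d)\big)\lra H^q\big(M_d^{\oo k}(b)\big)\lra\Sym^dU\oo H^q\big(M_d^{\oo(k-1)}(b)\big),\]
both outer terms vanish by induction. This proves \eqref{eq:main}, and \eqref{eq:OP} follows by \eqref{eq:Kpq}. Finally, $N_{3d-2}$ fails for $n\geq 2$ and $d\geq 3$ by \cite[Theorem~2.1]{OP}.
\end{proof}

\section{Syzygies of Segre--Veronese embeddings}\label{sec:segre}

Let $Y=\bb{P}^{n_1}\times\cdots\times\bb{P}^{n_m}$ be embedded by $L=\mc{O}(d_1,\cdots,d_m)$, where $m\geq 2$ and $1\leq d_1\leq\cdots\leq d_m$.

\begin{theorem}\label{thm:segre}
\leavevmode
\begin{enumerate}
\item The pair $(Y,L)$ has property $N_p$ for $p\leq\min(3d_1-3,\,2d_2+1)$. If $n_1\geq 2$, $d_1\geq 3$ and $2d_2\geq 3d_1-4$, then $N_p$ holds if and only if $p\leq 3d_1-3$.
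\item If $m=2$ and $L=\mc{O}(1,d)$, then $(Y,L)$ has property $N_{3d-3}$. If $n_2\geq 2$ and $d\geq 3$, then it does not have property $N_{3d-2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choosing a point in every factor but one makes the Koszul complex of the remaining factor a direct summand of the Koszul complex of $(Y,L)$. The negative statements therefore follow from \cite[Theorem~2.1]{OP}.

For (1), by \eqref{eq:Kpq} it suffices to prove that
\[H^2(Y,M_L^{\oo k}\oo L^t)=0\quad\text{for }t\geq 0\text{ and }k\leq\min(3d_1-1,\,2d_2+3).\]
We use induction on $m$, starting from \eqref{eq:main} for $m=1$, where the bound involving $d_2$ is omitted. Write $Y=Y'\times\bb{P}^{n_m}$ and $L=L'\boxtimes\mc{O}(d_m)$. Following \cite{ORS}, we split off the last factor, using the sequence
\[0\lra H^0(Y',L')\oo M_{d_m}\lra M_L\lra M_{L'}\boxtimes\mc{O}(d_m)\lra 0.\]
It gives a filtration of $M_L^{\oo k}\oo L^t$ whose quotients are direct sums of copies of
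\[\left(M_{L'}^{\oo s}\oo L'^{\,t}\right)\boxtimes M_{d_m}^{\oo(k-s)}\big((s+t)d_m\big),\qquad 0\leq s\leq k.\]
The first factor has no $H^2$ by induction, and the second has none by \eqref{eq:main}. Suppose that both have non-zero $H^1$. Then $s\geq 2$, since $L'$ is normally generated and $H^1(L'^{\,t})=0$. Corollary~\ref{cor:green} gives $k-s\geq sd_m+2$. Hence $k\geq 2d_2+4$, which is excluded. The K\"unneth formula completes the induction.

For (2), write $Y=\bb{P}W\times\bb{P}U$. The bundle $\bw^k(W\oo M_d)$ on $\bb{P}U$ has a right resolution with terms
\[\bw^{k-t}(W\oo\Sym^dU)\oo\Sym^tW\oo\mc{O}(td).\]
Its complex of sections is the degree $k$ strand of the Koszul complex of $(Y,L)$. Thus
\[K_{p,q}(Y,L)\cong H^q\Big(\bb{P}U,\bw^{p+q}(W\oo M_d)\Big).\]
This is a direct summand of $W^{\oo(p+q)}\oo H^q(M_d^{\oo(p+q)})$, which vanishes for $q\geq 2$ and $p\leq 3d-3$ by \eqref{eq:main}.
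\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
The first case of the conjecture that was open is the quartic embedding of $\bb{P}^3$. It has property $N_9$ and not $N_{10}$, and the same holds for the quartic embedding of $\bb{P}^n$ for every $n\geq 2$. By Theorem~\ref{thm:segre}, it also holds for $(\bb{P}^2)^m$ embedded by $\mc{O}(4,\cdots,4)$, for every $m$.
\end{example}

\begin{example}
Lemma~\ref{lem:column} can be compared with the computations in \cite{Vu}. They show that $H^1(\bw^4M_3(1))$ is the sum of the Schur functors indexed by
\[(7,5,1),\quad(7,3,3),\quad(6,5,2),\quad(5,5,3).\]
Each of these has three rows. Corollary~\ref{cor:green} excludes $\epsilon=0$, so column removal leads to
\[T^1((3,3);0)=S_{(5,1)}\oplus S_{(4,2)}\oplus S_{(3,3)}.\]
Deleting the first columns leaves $(6,4)$, $(6,2,2)$, $(5,4,1)$ and $(4,4,2)$, each of which does contain $(4,2)$.
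\end{example}

\begin{example}
Let $C^d_N$ be the matching complex whose faces are the collections of pairwise disjoint $d$-element subsets of an $N$-element set, where $d\geq 2$. By \cite[Theorem~5.3]{KRW}, the multiplicity of $S_\lambda$ in $K_{p,q}(n,d)$ for large $n$ equals the multiplicity of the Specht module indexed by $\lambda$ in $\widetilde H_{p-1}(C^d_{(p+q)d};\bb{Q})$. The Main Theorem therefore shows that for $1\leq k\leq 3d-1$ the reduced rational homology of $C^d_{kd}$ is concentrated in degree $k-2$. This is the topological form of the conjecture stated in \cite{Vu}.
\end{example}

\end{document}
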